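\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}
\title{Infinity-harmonic functions and the optimal H\"older exponent at the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Planar $\infty$-harmonic functions are $C^{1,1/3}$ in the interior, and are $C^1$ up to the boundary when the data are smooth. We determine the optimal H\"older exponent of the gradient up to the boundary. Let $m=9.4402\ldots$ be the first Dirichlet eigenvalue of $-\p_\eta^2+\eta\p_\eta$ on $(0,1)$, and let $\alpha_*=1/(m-1)=0.1184\ldots$. We prove that:
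\begin{itemize}[nosep]
\item If the domain and the boundary values are $C^{1,\beta}$, then the solution is $C^{1,\alpha}$ up to the boundary for all $\alpha<\min\{\alpha_*,\frac{\beta}{2+\beta}\}$.
\item This threshold is sharp for every $\beta$. In particular, $C^{1,1/3}$ regularity fails at the boundary for $C^\infty$ data.
\end{itemize}
The number $m$ enters through the correspondence, developed by K.~Xu, between $\infty$-harmonic functions, inverse mean curvature flow of cuspidal curves, and the heat equation.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega$ be a bounded domain and $g\in C^0(\p\Omega)$. The Dirichlet problem
\begin{equation}\label{eq:dirichlet}
\Delta_\infty u:=\D^2u(\D u,\D u)=0\ \ \text{in }\Omega,\qquad u=g\ \ \text{on }\p\Omega
\end{equation}
originates in Aronsson's work \cite{Ar67} on optimal Lipschitz extensions. By Jensen \cite{Je}, it has exactly one viscosity solution $u\in C^0(\bar\Omega)$. Viscosity solutions of $\Delta_\infty u=0$ are called \emph{$\infty$-harmonic}.

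The interior regularity in the plane is now understood. Savin \cite{Sa} obtained $C^1$, Evans--Savin \cite{ES} obtained $C^{1,\alpha}$ for a small $\alpha$, and Xu \cite{Xu} recently reached $C^{1,1/3}$, the regularity of Aronsson's solution $|x|^{4/3}-|y|^{4/3}$ \cite{Ar84}. In higher dimensions, solutions are everywhere differentiable by Evans--Smart \cite{ESm}, and the preprint \cite{OAI} gives an interior $C^{1,\alpha}$ estimate with a non-explicit exponent.

Less is known at the boundary. Wang--Yu \cite{WY} showed that $u\in C^1(\bar\Omega)$ when $\Omega\subset\RR^2$ and $g$ are of class $C^2$. Hong showed that $u$ is differentiable at each boundary point where the data are \cite{Ho13}, and that $C^1$ data do not force $\D u$ to be continuous \cite{Ho14}. Global $C^{1,1/3}$ bounds under additional hypotheses are discussed in \cite[Section 7]{WJ}. For $p$-harmonic functions with $p<\infty$, the gradient is H\"older continuous up to the boundary by Lieberman \cite{Li}. To our knowledge it has remained open whether this is true for $p=\infty$, and whether the exponent $1/3$ persists at the boundary.

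We answer the first question affirmatively and the second negatively, and we find the correct exponent. Let $m$ be the smallest number for which
\begin{equation}\label{eq:m}
\psi''-\eta\psi'+m\psi=0,\qquad\psi(0)=\psi(1)=0
\end{equation}
has a nonzero solution. Numerically $m=9.4402\ldots$. Set
\[\alpha_*=\frac1{m-1}=0.1184\ldots,\qquad\alpha(\beta)=\min\Big\{\alpha_*,\frac\beta{2+\beta}\Big\}.\]
Thus $\alpha(\beta)=\alpha_*$ exactly when $\beta\geq\beta_*:=2/(m-2)=0.2688\ldots$.

\begin{theorem}\label{thm:reg}
Let $0<\beta\leq1$, let $\Omega\subset\RR^2$ be a bounded $C^{1,\beta}$ domain, and let $g\in C^{1,\beta}(\p\Omega)$. Then for each $0<\alpha<\alpha(\beta)$, the solution of \eqref{eq:dirichlet} belongs to $C^{1,\alpha}(\bar\Omega)$, and
\[\|u\|_{C^{1,\alpha}(\bar\Omega)}\leq C(\Omega,\alpha,\beta)\,\|g\|_{C^{1,\beta}(\p\Omega)}.\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
For each $0<\beta\leq1$, there are a bounded $C^\infty$ domain $\Omega\subset\RR^2$ and $g\in C^{1,\beta}(\p\Omega)$, such that the solution of \eqref{eq:dirichlet} is not in $C^{1,\alpha}(\bar\Omega)$ for any $\alpha>\alpha(\beta)$. If $\beta\geq\beta_*$, one can take $g\in C^\infty(\p\Omega)$, with $\p\Omega$ straight and $g$ linear near the singular point.
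\end{theorem}

Let us explain where $m$ comes from. The main idea of \cite{Xu}, which builds on Moser \cite{Mo}, is that the level curves of $|\D u|$ are cuspidal curves moving by inverse mean curvature flow (IMCF). Their support function solves a heat equation, which remains valid across the cusps. In terms of the Legendre transform $h$ of $u$, and the coordinates $\D u=e^s(\cos\theta,\sin\theta)$, this equation is
\begin{equation}\label{eq:heat}
h_s+h_{\theta\theta}=0.
\end{equation}
A closely related linearization is used by Brustad \cite{Br22,Br26}.

Suppose now that $\Omega=\{y>0\}$ and $g=x$. Along $\p\Omega$, the gradient lies on the curve $e^s\cos\theta=1$, and $h=0$ there. So the linear boundary values turn into a Dirichlet condition for \eqref{eq:heat}. A point where $\D u$ is tangent to $\p\Omega$ corresponds to the tip of this curve, which is asymptotic to the parabola $2s=\theta^2$. Inside the parabola, the first odd self-similar solution is
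\[h=(2s)^{m/2}\,\psi\big(\theta/\sqrt{2s}\big).\]
It describes a family of arches that shrink to a boundary point. Each arch has two cusps and has both feet on $\p\Omega$. An arch along which $\D u$ turns by an angle $\rho$ has width about $\rho^{m-2}$ and height about $\rho^{m-1}$. This gives the exponent $1/(m-1)$.

The same solution shows that nothing worse can happen. Near a boundary point, we rescale $u$ in thin boxes and obtain a solution $v$ of a limit equation in a half-plane. We then count the sign changes of the difference between $v$ and the rescaled arch solution, in the spirit of the Sturmian principle. If $v$ grows more slowly than the arch solution, the count shows that the normal derivative of $v$ is monotone along the boundary. This is the main step in a Liouville theorem, from which Theorem \ref{thm:reg} follows.

\subsection{Organization and remarks}

Section \ref{sec:prelim} collects the tools. Section \ref{sec:ex} constructs the singular solutions and proves Theorem \ref{thm:sharp}. Section \ref{sec:liouville} contains the Liouville theorem, and Section \ref{sec:reg} deduces Theorem \ref{thm:reg}.

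\begin{remark}\

\begin{enumerate}[label=(\roman*),nosep]
\item The two theorems identify $\alpha(\beta)$ as the supremum of the admissible exponents. We do not decide whether the endpoint $\alpha=\alpha(\beta)$ is admissible.
\item Theorem \ref{thm:sharp} holds in $\RR^n$ for all $n\geq2$. Indeed, our domain lies in $\{y>0\}$, and $(x,w)\mapsto u(x,|w|-1)$, $w\in\RR^{n-1}$, is $\infty$-harmonic in the corresponding domain of revolution.
\item Theorem \ref{thm:reg} uses the interior estimates of \cite{Xu}. Theorem \ref{thm:sharp} does not.
\end{enumerate}
\end{remark}

\section{Preliminaries and notations}\label{sec:prelim}

We use the following notations:
\begin{itemize}[nosep]
\item $z=(x,y)$ is a point of $\RR^2$, and $\HH=\{y>0\}$.
\item $B(z,r)$ is an open disk, $B(r)=B(0,r)$, and $Q_\lambda(r)=(-r,r)\times(-\lambda r,\lambda r)$.
\item $\tau_\theta=(\cos\theta,\sin\theta)$, and $\xi^\perp$ is $\xi$ rotated counterclockwise by $\pi/2$.
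\item $a_*=1/(m-2)$, so that $\alpha_*=a_*/(1+a_*)$.
\end{itemize}
All nonlinear equations are understood in the viscosity sense.

\subsection{\texorpdfstring{$\infty$}{Infinity}-Harmonic functions}

Besides Jensen's comparison principle \cite{Je} and the interior Lipschitz estimate \cite{CEG}, we need three known results.

\begin{theorem}[{\cite[Theorems 1.1 and 8.2]{Xu}, \cite[Theorem 5.2]{ES}}]\label{thm:interior}
Planar $\infty$-harmonic functions are $C^{1,1/3}_{\rm loc}$. Moreover, there are universal constants $\lambda_0,c_0,C_0>0$ with the following property. If $\lambda\leq\lambda_0$, and $u$ is $\infty$-harmonic with $|u-x|\leq c_0\lambda^2$ in $Q_\lambda(4)$, then in $Q_\lambda(1)$ we have
\[|u_x-1|\leq C_0\lambda^2,\qquad|u_y|\leq C_0\lambda,\qquad[\D u]_{C^{0,1/3}}\leq C_0\lambda^{2/3}.\]
\end{theorem}

The first two bounds are due to Evans--Savin, and the rest is due to Xu.

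\begin{theorem}[\cite{Ho13}]\label{thm:hong}
Let $u\in C^0(\bar\Omega)$ be $\infty$-harmonic in $\Omega$. If $\p\Omega$ and $u|_{\p\Omega}$ are differentiable at $z\in\p\Omega$, then $u$ is differentiable at $z$.
\end{theorem}

\begin{lemma}[{\cite[Lemma 4.6]{Xu}}]\label{lem:criterion}
Let $u\in C^1$ and $\D u(z)\neq0$. Let $\gamma:(-\e,\e)\to\RR^2$ be an ascending gradient line of $u$, parametrized by arclength, with $\gamma(0)=z$. If $u\circ\gamma$ is convex on $[0,\e)$ and concave on $(-\e,0]$, then $u$ is $\infty$-harmonic at $z$.
\end{lemma}

\subsection{The flat equation}

Following the scaling of \cite{ES}, write $u(x,\delta y)=x+\delta^2v(x,y)$. Then $u$ is $\infty$-harmonic if and only if
\[\cA_\delta v:=(1+\delta^2v_x)^2v_{xx}+2(1+\delta^2v_x)v_yv_{xy}+v_y^2v_{yy}=0.\]
We write $\cA=\cA_0$, and call $\cA v=0$ the \emph{flat equation}. Note that $\cA v$ is the second derivative of $v$ in the direction $(1,v_y)$. The flat equation is preserved by translations, and by replacing $v$ with any of
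\begin{equation}\label{eq:sym}
\begin{gathered}
v+bx+d,\qquad v(x,y+kx)-ky,\qquad v(x,-y),\qquad-v(-x,y),\\
\sigma\lambda^{-2}v(\sigma x,\lambda y)\quad(\sigma,\lambda>0).
\end{gathered}
\end{equation}

The flat equation has a comparison principle on bounded open sets. Indeed, if $v$ is a subsolution, then $\cA(v+\e x^2)\geq2\e$. The operator $\cA$ is degenerate elliptic and is a continuous function of $(\D v,\D^2v)$ alone, so the theorem on sums \cite[Theorem 3.2]{CIL} compares this strict subsolution with any supersolution.

\begin{lemma}\label{lem:flat}\

\begin{enumerate}[label=(\roman*),nosep]
\item For each $M\geq1$ there are $\delta_1,C>0$ as follows. If $0\leq\delta\leq\delta_1$, and $\cA_\delta v=0$ and $|v|\leq M$ in $B(2)$, then in $B(1)$ the function $v$ is $C$-Lipschitz, is differentiable in $y$, and satisfies
\[|v_y(x,y)-v_y(x,y')|\leq C|y-y'|^{1/3}.\]
\item In a disk, the flat equation is uniquely solvable for any continuous boundary values.
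\end{enumerate}
\end{lemma}

\begin{proof}
First let $\delta>0$. Set $l=\min\{\frac1{16},\frac{c_0}{256M}\}$ and $\lambda=\frac\delta{16l}$. Given $(x_0,y_0)\in B(1)$, the function
\[\tilde u(z)=l^{-1}\big[u\big((x_0,\delta y_0)+lz\big)-x_0\big]\]
satisfies $|\tilde u-x|\leq M\delta^2/l\leq c_0\lambda^2$ in $Q_\lambda(4)$. Theorem \ref{thm:interior} gives (i) for small $\delta>0$. Only the values of $v$ in $B(3/2)$ were used.

For (ii), let $v_\delta$ solve $\cA_\delta v_\delta=0$ with the given boundary values. Affine functions solve all these equations and the disk is strictly convex, so they provide barriers at each boundary point, independently of $\delta$. By this and (i), a subsequence of $v_\delta$ converges uniformly on the closed disk. The limit solves the flat equation, and it is unique by comparison. Applying this approximation in $B(3/2)$ gives (i) for $\delta=0$.
\end{proof}

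\begin{remark}\label{rmk:reflection}
An $\infty$-harmonic function that vanishes continuously on a straight piece of boundary extends across it by odd reflection. To see this, solve the Dirichlet problem with the reflected boundary values in a small disk centered on the line. By uniqueness the solution is odd, so it vanishes on the diameter and agrees with the given function in the half-disk. By Lemma \ref{lem:flat}(ii) and \eqref{eq:sym}, the same holds for the flat equation across $\{x=0\}$. The flat equation has no such symmetry across $\{y=0\}$.
\end{remark}

\subsection{Hermite functions}

The substitution $\varphi=e^{-\eta^2/4}\psi$ turns \eqref{eq:m} into $-\varphi''+(\frac{\eta^2}4-\frac12)\varphi=m\varphi$. Hence
\[\pi^2-\tfrac12<m<\pi^2-\tfrac14,\qquad\text{and so}\qquad a_*<\tfrac17.\]
Likewise, the second eigenvalue exceeds $4\pi^2-\frac12>m+2$. The proofs use no other numerical information about $m$.

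For $\mu\geq m$, let $\psi$ solve $\psi''-\eta\psi'+\mu\psi=0$ with $\psi(0)=0$ and $\psi'(0)=1$. Define
\[X=-\psi'',\qquad Y=\psi'-\eta\psi''.\]
Then $X$ is odd, $Y$ is even, and
\begin{equation}\label{eq:XY}
Y'=\eta X',\qquad(\mu-1)YX'-(\mu-2)XY'=(X')^2.
\end{equation}
The curve $(X,Y)$ is the arch mentioned in the introduction.

\begin{lemma}\label{lem:hermite}
There are $0<\eta_c<\eta_0\leq1$, with $\eta_0=1$ if $\mu=m$, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item $X>0$ on $(0,\eta_0]$, and $Y>0$ on $[0,\eta_0)$, and $Y(\eta_0)=0>Y'(\eta_0)$;
\item $X'>0$ on $[0,\eta_c)$, and $X'<0$ on $(\eta_c,\eta_0]$, and $X''(\eta_c)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta_1$ be the first positive zero of $\psi$. By Sturm comparison $\eta_1\leq1$, with equality if $\mu=m$. With $G=e^{-\eta^2/2}$ we have
\[(G\psi')'=-\mu G\psi,\qquad(GX)'=(\mu-1)G\psi',\qquad(GX')'=-(\mu-2)GX.\]
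By the first identity, $\psi'$ changes sign exactly once in $(0,\eta_1)$. By the second, $GX$ first increases and then decreases there. Since $X(0)=0$ and $X(\eta_1)=-\eta_1\psi'(\eta_1)>0$, we get $X>0$ on $(0,\eta_1]$. By the third, $GX'$ has negative derivative on $(0,\eta_1]$, and it starts from $X'(0)=\mu-1>0$.

Now $Y(0)=1$, and $Y(\eta_1)=(1-\eta_1^2)\psi'(\eta_1)\leq0$, and $Y'=\eta X'$. So $X'$ changes sign at some $\eta_c<\eta_1$, and $Y$ has exactly one zero $\eta_0$ in $[0,\eta_1]$, which lies beyond $\eta_c$.
\end{proof}

\section{From the heat equation to boundary singularities}\label{sec:ex}

The goal of this section is the following construction.

\begin{theorem}\label{thm:example}
For each $\mu\geq m$ there are a neighborhood $N$ of $0$ in $\bar\HH$, and a function $U\in C^1(N)$ which is $\infty$-harmonic in $N\cap\HH$, such that:
\begin{enumerate}[label=(\roman*),nosep]
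\item for $\alpha>1/(\mu-1)$, the function $U$ is not $C^{1,\alpha}$ in any neighborhood of $0$ in $\bar\HH$;
\item $U(x,0)=x$ if $\mu=m$, and $U(\cdot,0)$ is $C^{1,2/(\mu-2)}$ near $0$ in general;
\item there is a bounded smooth domain $\Omega$ with $\bar\Omega\subset N$, which agrees with $\HH$ near $0$, such that $U|_{\p\Omega}$ is smooth away from $0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:sharp} assuming Theorem \ref{thm:example}]
If $\beta\geq\beta_*$, take $\mu=m$. Otherwise take $\mu=2+2/\beta>m$, and note that $1/(\mu-1)=\beta/(2+\beta)$.
\end{proof}

Blowing up the solution with $\mu=m$ gives the comparison function for Section \ref{sec:liouville}.

\begin{cor}\label{cor:V}
There is $V\in C^1(\bar\HH)$ with $\cA V=0$ in $\HH$ and $V(x,0)=V(0,y)=0$, such that for some $c_1,c_2>0$,
\begin{equation}\label{eq:V}
V_y(x,0)=c_1\sgn(x)|x|^{a_*},\qquad V_x\geq c_2\,y\big(|x|+y^{1/(1+a_*)}\big)^{a_*-1}\quad\text{in }\HH.
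\end{equation}
\end{cor}

As in \cite[Section 4]{Xu}, we recover cuspidal curves from a solution of the heat equation, prove that they form an embedded family, and check the equation along the trajectories of the cusps. Let $h(s,\theta)$ solve \eqref{eq:heat}, and regard it as a function of $\xi=e^s\tau_\theta$. Set
\begin{equation}\label{eq:Z}
Z=\D_\xi h=e^{-s}\big(h_s\tau_\theta+h_\theta\tau_\theta^\perp\big),\qquad\cR=e^{-s}(h_{s\theta}-h_\theta).
\end{equation}
Then \eqref{eq:heat} gives
\begin{equation}\label{eq:dZ}
\p_\theta Z=\cR\,\tau_\theta,\qquad\p_sZ\cdot\tau_\theta^\perp=\cR,\qquad\det(\p_sZ,\p_\theta Z)=-\cR^2.
\end{equation}
So $\cR$ is the signed radius of curvature of the curves $Z(s,\cdot)$, and is also their normal speed. This is the IMCF. When $Z$ is injective, we define $U$ by
\begin{equation}\label{eq:U}
U\circ Z=\xi\cdot Z-h,\qquad\text{so that}\qquad d(U\circ Z)=\xi\cdot dZ.
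\end{equation}

In this section, $O(\rho^2)$ denotes a smooth function of $(\rho,\eta)$ for which each derivative $(\rho\p_\rho)^i\p_\eta^j$, $i,j\geq0$, is bounded by a multiple of $\rho^2$.

\begin{lemma}\label{lem:h}
Let $\mu\geq m$. There are a region of the $(s,\theta)$-plane with coordinates $(\rho,\eta)\in(0,\rho_0)\times[-\eta_0,\eta_0]$, and a smooth solution $h$ of \eqref{eq:heat} there, odd in $\theta$, such that
\[s=s(\rho)=\tfrac12\rho^2\big(1+O(\rho^2)\big),\qquad\theta=\rho\eta\,k(\rho),\qquad h=\rho^\mu\big(\psi(\eta)+O(\rho^2)\big),\]
where $k=1+O(\rho^2)$. On $\{\eta=\pm\eta_0\}$, the second coordinate of $Z$ vanishes. If $\mu=m$, then also $h=0$ and $\xi_1=1$ there.
\end{lemma}

\begin{proof}
\textbf{Case 1:} $\mu>m$. Take $s=\rho^2/2$ and $h=\rho^\mu\psi(\theta/\rho)$, which solves \eqref{eq:heat}. The second coordinate of $Z$ is $\rho^{\mu-1}(Y(\theta/\rho)+O(\rho^2))$. As $\eta_0$ is a simple zero of $Y$, this coordinate vanishes at $\theta=\pm\rho\eta_0k(\rho)$ for some $k=1+O(\rho^2)$.

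\textbf{Case 2:} $\mu=m$. Take $s=-\log\cos\rho$ and $\theta=\rho\eta$, so that $\xi_1=1$ when $\eta=\pm1$. Set $c=\rho\cot\rho=1+O(\rho^2)$. Define $t=-\log\rho+O(\rho^2)$ by $dt=-d\rho/(c\rho)$. In the variables $(t,\eta)$, equation \eqref{eq:heat} reads $h_t=h_{\eta\eta}-c\eta h_\eta$. Substituting $h=e^{-mt+c\eta^2/4}w$, it becomes
\[w_t=Lw+bw,\qquad L=\p_\eta^2+m+\frac12-\frac{\eta^2}4,\qquad b=\frac{c-1}2-\frac{(c^2-1+c_t)\eta^2}4.\]
Here $b$ and all its derivatives are $O(e^{-2t})$. With Dirichlet conditions on $(0,1)$, the kernel of $L$ is spanned by $\varphi=e^{-\eta^2/4}\psi>0$, and the rest of the spectrum lies below $-2$.

Solve this equation on $[t_0,\infty)\times[0,1]$, with zero lateral values and $w(t_0)=\varphi$. Comparison with $\varphi\exp(\pm C\int_{t_0}^te^{-2t'}dt')$ gives $C^{-1}\varphi\leq w\leq C\varphi$. By Duhamel's formula and the spectral gap, $\|w(t)-c_\infty\varphi\|_{L^2}\leq Ce^{-2t}$ for some $c_\infty>0$. Parabolic estimates up to the lateral boundary give the same decay for all derivatives when $t\geq t_0+1$.

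Divide $w$ by $c_\infty$ and extend it oddly in $\eta$. The coefficients are even, so this gives a solution $h$ with the stated expansion. Since $h$ vanishes along the line $\{\xi_1=1\}$, we have $\p h/\p\xi_2=0$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Take $h$ from Lemma \ref{lem:h}, and write $Z=(x,y)$. From \eqref{eq:Z} and $h_s=-h_{\theta\theta}$ we obtain
\begin{equation}\label{eq:asymp}
x=\rho^{\mu-2}\big(X+O(\rho^2)\big),\quad y=\rho^{\mu-1}\big(Y+O(\rho^2)\big),\quad\cR=\rho^{\mu-3}\big(X'+O(\rho^2)\big).
\end{equation}
Decrease $\rho_0$ if needed. By Lemmas \ref{lem:hermite} and \ref{lem:h}, we have $y>0$ for $|\eta|<\eta_0$. Also, $\cR$ vanishes exactly on two curves $\eta=\pm(\eta_c+O(\rho^2))$, and is positive between them.

\medskip
\textbf{Step 1.} Embeddedness. Introduce coordinates $(r,\phi)\in(0,\infty)\times[0,\pi]$ on $\bar\HH\setminus\{0\}$ by
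\[(x,y)=(r^{\mu-2}\cos\phi,\ r^{\mu-1}\sin\phi).\]
Since $(X,Y)\neq0$ on $[-\eta_0,\eta_0]$, we have $r\circ Z=\rho\,(r_0(\eta)+O(\rho^2))$ with $r_0$ smooth and positive. Hence $(r\circ Z,\eta)\in(0,r_1)\times[-\eta_0,\eta_0]$ can be used as coordinates near $\rho=0$. In these coordinates $Z$ takes the form $(r,\eta)\mapsto(r,\phi(r,\eta))$.

By the last identity of \eqref{eq:dZ}, the derivative $\p_\eta\phi$ does not change sign, and it vanishes only where $\cR=0$. For each $r$, this happens at just two points. So $\phi(r,\cdot)$ decreases strictly from $\pi$ to $0$. Thus $Z$ is a homeomorphism onto $N\setminus\{0\}$, where $N=\{r<r_1\}\cup\{0\}$.

\medskip
\textbf{Step 2.} The equation. Define $U$ by \eqref{eq:U} and $U(0)=0$. It is continuous and odd in $x$. The two curves $\{\cR=0\}$ are mapped to two smooth graphs over the $x$-axis, by \eqref{eq:asymp} and $X(\eta_c)>0$. As in \cite{Xu}, we call these graphs ridges.

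Away from the ridges and the origin, $Z$ is a local diffeomorphism. There $U$ is smooth with $\D U\circ Z=\xi$. This gradient extends continuously to $N$, so $U\in C^1(N)$. The curves $Z(s,\cdot)$ are tangent to $\D U$ by \eqref{eq:dZ}, and $|\D U|=e^s$ on them. Hence $\Delta_\infty U=0$ off the ridges.

Let $z=Z(s_1,\theta_1)$ lie on the ridge in $\{x>0\}$. By \eqref{eq:dZ} we have $dZ\cdot\tau_\theta^\perp=\cR\,ds=0$ along this ridge. So the ridge, oriented by increasing $\rho$, is an ascending gradient line, and $|\D U|$ increases along it. Also, $\cR(s_1,\theta)>0$ for $\theta$ slightly below $\theta_1$. So $Z(s_1,\cdot)$ is an ascending gradient line that arrives at $z$, and $|\D U|$ is constant along it. Joining the two at $z$, we obtain a curve to which Lemma \ref{lem:criterion} applies. The other ridge follows by symmetry.

\medskip
\textbf{Step 3.} Items (i) and (ii). For small $\rho$ we have $0=x(\rho,0)<x(\rho,\eta_0)<x(\rho,\eta_c)$. So $x(\rho,\eta)=x(\rho,\eta_0)$ for some $\eta\in(0,\eta_c)$. The points $Z(\rho,\eta)$ and $Z(\rho,\eta_0)$ are at most $C\rho^{\mu-1}$ apart. The values of $\D U$ at these points differ by at least $(\eta_0-\eta_c)\rho/2$. This proves (i).

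If $\mu=m$, then \eqref{eq:U} and Lemma \ref{lem:h} give $U(x,0)=x$. In general, on $\{\eta=\eta_0\}$ we have $U_x=1+O(\rho^2)$ and $x=\rho^{\mu-2}(X(\eta_0)+O(\rho^2))$. Hence $|U_{xx}(x,0)|\leq C|x|^{\frac2{\mu-2}-1}$, which proves (ii).

\medskip
\textbf{Step 4.} Item (iii). The boundary of $\Omega$ has to cross the ridges, where $U$ is not smooth. Take a short smooth arc $\sigma$ in the $(\rho,\eta)$-plane, which crosses one of the curves $\{\cR=0\}$ transversally and along which $d\rho\neq0$. At the crossing point we have $\p_\eta Z=0$ and $\p_\rho Z\neq0$. So $Z\circ\sigma$ is a smooth regular arc, and by Step 1 it passes from one side of the ridge to the other. By \eqref{eq:U}, the function $U$ is smooth along it.

Choose such an arc for each ridge, and a short segment of the $x$-axis around $0$. The ridges divide $N\cap\HH$ into three sectors. Joining the three pieces by one arc in each sector, we obtain a smooth Jordan curve. Let $\Omega$ be its interior.
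\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:V}]
Let $\mu=m$. The functions
\[v_\delta(x,y)=\delta^{-m}\big[U(\delta^{m-2}x,\delta^{m-1}y)-\delta^{m-2}x\big]\]
solve $\cA_\delta v_\delta=0$ and vanish on both axes. By \eqref{eq:XY} and the argument of Step 1, the map $Z_0(\rho,\eta)=(\rho^{m-2}X,\rho^{m-1}Y)$ is a homeomorphism from $(0,\infty)\times[-1,1]$ to $\bar\HH\setminus\{0\}$. Suppose $(\delta^{m-2}x,\delta^{m-1}y)=Z(\delta\rho,\eta)$. Then, as $\delta\to0$ and uniformly for bounded $(x,y)$,
\[(x,y)=Z_0(\rho,\eta)+o(1),\qquad\D v_\delta(x,y)=\big(\tfrac12\rho^2(1-\eta^2),\,\rho\eta\big)+o(1).\]
Hence $v_\delta$ converges in $C^1_{\rm loc}(\bar\HH)$ to a solution $V$ of the flat equation, with
\[\D V\circ Z_0=\big(\tfrac12\rho^2(1-\eta^2),\,\rho\eta\big).\]
Setting $\eta=\pm1$ gives the first part of \eqref{eq:V}. The second part holds because $Y$ is comparable to $1-\eta^2$, and $\rho^{m-2}$ is comparable to $|x|+y^{1/(1+a_*)}$.
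\end{proof}

\section{A Liouville theorem for the flat equation}\label{sec:liouville}

\begin{theorem}\label{thm:liouville}
Let $P$ be $\RR^2$ or an open half-plane, and let $0<a<a_*$. Suppose that $v\in C^0(\bar P)$ solves $\cA v=0$ in $P$, is affine on $\p P$, and satisfies
\begin{equation}\label{eq:growth}
|v(x,y)|\leq C\big(1+|x|+|y|^{1/(1+a)}\big)^{1+2a}.
\end{equation}
Then $v$ is affine.
\end{theorem}

The essential case is $P=\HH$ with $v(x,0)=0$. There we study the normal derivative $q(x)=v_y(x,0)$. Comparison with $V$ shows that $q$ is nonincreasing, and an explicit barrier then shows that $q$ is constant. This allows us to extend $v$ to the whole plane.

We first show that $q$ exists. The proof adapts the cone arguments of \cite{CEG,WY,Ho13} to the flat equation.

\begin{lemma}\label{lem:q}
Let $v\in C^0(\bar\HH)$ solve $\cA v=0$ in $\HH$, with $v(x,0)=0$. Suppose $|v|\leq M$ on $[-4,4]\times[0,4]$, where $M\geq1$. Then $v$ is $C(M)$-Lipschitz on $[-1,1]\times[0,1]$, and $\lim_{y\searrow0}v(0,y)/y$ exists.
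\end{lemma}

\begin{proof}
For $E\geq0$, the function
\[K_E(x,y)=\frac{y^2}{2x}+Ex\qquad(x>0)\]
solves the flat equation. It satisfies $K_E\geq\sqrt{2E}\,|y|$, with equality when $|y|=\sqrt{2E}\,x$.

Set $r_0=1/(4M)$. Let $z_0=(x_0,y_0)$ with $|x_0|\leq7/2$ and $0\leq y_0\leq1$, and let $x_0<x_1\leq x_0+r_0$. We claim that the inequality
\begin{equation}\label{eq:cone}
v(z)\leq v(z_0)+K_E(z-z_0)
\end{equation}
holds in the rectangle $(x_0,x_1]\times[0,4]$ once it holds on the right and bottom sides. Indeed, it holds on the top side by the choice of $r_0$. On $\{x=x_0+\e\}$ it holds up to an error that tends to $0$ with $\e$. So the comparison principle applies. If $y_0=0$, the condition on the bottom side is automatic.

Take $y_0=0$, $x_1=x_0+r_0$ and $E=M/r_0$. Choosing $x_0=x-r_0y/4$, we get $v(x,y)\leq9My$ on $[-3,3]\times[0,4]$. Applying this also to $\check v(x,y)=-v(-x,y)$ gives $|v|\leq9My$ there. The Lipschitz bound follows from Lemma \ref{lem:flat}(i), applied to $\lambda^{-1}v(z+\lambda\,\cdot)$ with $\lambda=y/2$.

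Next, consider
\[S(r)=\frac1r\max_{0\leq y\leq4}\Big(v(r,y)-\frac{y^2}{2r}\Big)\geq0.\]
By \eqref{eq:cone} with $z_0=0$, this is nondecreasing on $(0,r_0]$. Let $E=S(0^+)$, and define $\check S,\check E$ in the same way from $\check v$. By symmetry we may assume $E\geq\check E$. Set $k=\sqrt{2E}$ and $k_\e=\sqrt{2(E+\e)}$ for $\e>0$.

Choose $r<r_0$ with $S(r),\check S(r)<E+\e$. Then \eqref{eq:cone}, with the constant $E+\e$, holds strictly on $\{x=r\}$ when $z_0=0$. So it holds there for all $z_0$ near $0$. Using boundary points $z_0$, and arguing likewise for $\check v$, we obtain
\begin{equation}\label{eq:ke}
|v(x,y)|\leq k_\e y\qquad\text{near }0.
\end{equation}
This gives the condition on the bottom side for all $z_0\in\HH$ near $0$. So for these $z_0$ as well, \eqref{eq:cone} holds in $(x_0,r]\times[0,4]$ with the constant $E+\e$.

For small $t>0$, choose $y_t$ with $v(t,y_t)\geq K_E(t,y_t)$. Since $v\leq9My$, we have $y_t\leq18Mt$. By \eqref{eq:ke}, each limit point $p$ of $y_t/t$ satisfies $p^2+k^2\leq2k_\e p$ for all $\e$. Hence $y_t/t\to k$. Now fix $n>0$, and apply \eqref{eq:cone} with $z_0=(0,y)$ and $z=(t,y_t)$, where $t=ny$. For small $y$ this gives
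\[\frac{v(0,y)}y\geq\frac{K_E(t,y_t)-K_{E+\e}(t,y_t-y)}y=\frac{y_t}t-\frac1{2n}-\e n.\]
Let $y\to0$, then $\e\to0$, then $n\to\infty$. Together with \eqref{eq:ke}, we get $v(0,y)/y\to k$.
\end{proof}

The barrier is the following.

\begin{lemma}\label{lem:barrier}
There is $\Psi\in C^{1,1}_{\rm loc}(\HH)$ such that:
\begin{enumerate}[label=(\roman*),nosep]
\item $\Psi_y\geq c\,(|x|+y^{3/4})^{1/3}$ for some $c>0$, and $\Psi_y=x^{1/3}$ in $\{4y\leq3x_+^{4/3}\}$;
\item $\cA\Psi$ agrees almost everywhere with a continuous function that is strictly decreasing in $y$;
\item in $\{4y>3x_+^{4/3}\}$, the function $\Psi$ is smooth and $\cA\Psi=\Psi_{xx}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\{4y\geq3x_+^{4/3}\}$, let $p$ be the positive root of $p^4+2xp=4y$. Then $2p^3+x>0$, and $p^3\geq x$, with equality exactly on the curve $\Sigma=\{4y=3x_+^{4/3}\}\cap\HH$. Set $\Psi=\frac15p^5+\frac14xp^2$. Using $p_x=-p/(2p^3+x)$ and $p_y=2/(2p^3+x)$, we find
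\[\Psi_y=p,\qquad\Psi_x=-\frac{p^2}4,\qquad\cA\Psi=\Psi_{xx}=\frac{p^2}{2(2p^3+x)}.\]
The last expression has $p$-derivative $p(x-p^3)/(2p^3+x)^2$, which is negative off $\Sigma$.

In $\{4y\leq3x_+^{4/3}\}$, set $\Psi=x^{1/3}y-\frac3{10}x^{5/3}$. Here $\cA\Psi=\frac13x^{-1/3}-\frac29x^{-5/3}y$.

On $\Sigma$, both definitions give
\[\Psi=\tfrac9{20}x^{5/3},\qquad\D\Psi=\big(-\tfrac14x^{2/3},\,x^{1/3}\big),\qquad\cA\Psi=\tfrac16x^{-1/3}.\]
Finally, $\Psi_y(\lambda^3x,\lambda^4y)=\lambda\Psi_y(x,y)$, and $\Psi_y$ extends to a positive continuous function on $\bar\HH\setminus\{0\}$. This gives the lower bound in (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Condition \eqref{eq:growth} is preserved by translations and by the operations \eqref{eq:sym}. It says that the solutions
\[v_R(x,y)=R^{-1-2a}v(Rx,R^{1+a}y),\qquad R\geq1,\]
are uniformly bounded on bounded sets.

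\medskip
\textbf{Case 1:} $P=\RR^2$. Lemma \ref{lem:flat}(i), applied to $v_R$ with $R$ large, gives
\[|v_y(x,y)-v_y(x,y')|\leq CR^{a-(1+a)/3}|y-y'|^{1/3}.\]
Since $a<1/2$, letting $R\to\infty$ shows that $v=b(x)+c(x)y$. The function $w=\lambda^{-1}v(x,\lambda y)$ solves
\[w_{xx}+2\lambda^{-1}w_yw_{xy}+\lambda^{-2}w_y^2w_{yy}=0.\]
Letting $\lambda\to\infty$, we find that $c(x)y$ solves $w_{xx}=0$, so $c$ is affine. By \eqref{eq:growth} we have $|c(x)|\leq C(1+|x|)^a$, so $c$ is constant. The equation now says that $b$ is affine.

\medskip
\textbf{Case 2:} $\p P$ is vertical. By \eqref{eq:sym}, we may assume that $\p P=\{x=0\}$ and $v=0$ there. Remark \ref{rmk:reflection} reduces this to Case 1.

\medskip
\textbf{Case 3:} $\p P$ is not vertical. By \eqref{eq:sym}, we may assume that $P=\HH$ and $v(x,0)=0$. By Lemma \ref{lem:q}, the derivative $q(x)=v_y(x,0)$ exists for every $x$. Applying the same lemma to $v_R$, we get for all $R\geq1$
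\begin{equation}\label{eq:lip}
|v_x|\leq CR^{2a},\quad|v_y|\leq CR^a\qquad\text{a.e. in }\ P_R:=[-R,R]\times[0,R^{1+a}].
\end{equation}

\begin{claim}\label{claim:monotone}
$q$ is nonincreasing.
\end{claim}

\begin{proof}
Suppose that $x_1<x_2$ and $q(x_1)<k_1<k_2<q(x_2)$. Consider the solution $W=\lambda^{-2}V(x-x_0,\lambda y)$. By \eqref{eq:V}, on the $x$-axis $\sgn(W_y)|W_y|^{1/a_*}$ is an affine function, with zero at $x_0$ and slope $(c_1/\lambda)^{1/a_*}$. So we may choose $\lambda$ and $x_0$ such that $W_y(x_i,0)=k_i$ for $i=1,2$.

Let $D=v-W$, which vanishes on the $x$-axis. Then $D<0$ on a short vertical segment above $(x_1,0)$, and $D>0$ on a short vertical segment above $(x_2,0)$.

For large $R$, \eqref{eq:V} gives $W_x\geq cR^{a_*-1}y$ in $P_R$. Also $W(x_0,y)=0$. Hence $\pm W(\pm R,y)\geq cR^{a_*}y$, and $W_x\geq cR^{a_*+a}$ on the top side of $P_R$. Compare these bounds with \eqref{eq:lip}, and recall that $a<a_*$. For large $R$, we find that $D$ is positive on the left side of $P_R$, strictly decreasing along the top side, and negative on the right side. So $\p P_R\cap\HH$ consists of an arc $\Gamma_+$ on the left where $D>0$, a single zero of $D$, and an arc $\Gamma_-$ on the right where $D<0$.

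By the comparison principle, each connected component of $\{D<0\}\cap P_R$ meets $\Gamma_-$, and each connected component of $\{D>0\}\cap P_R$ meets $\Gamma_+$. So $(x_1,0)$ is joined to $\Gamma_-$ by a path in $P_R$ on which $D<0$, apart from its initial point. Likewise, $(x_2,0)$ is joined to $\Gamma_+$ by a path on which $D>0$. These paths are disjoint. This is impossible, because $(x_1,0)$, $(x_2,0)$, $\Gamma_-$, $\Gamma_+$ lie on $\p P_R$ in this cyclic order.
\end{proof}

\begin{claim}\label{claim:barrier}
If $k>0$ and $q<k$ on some interval $[x_0,\infty)$, then $q\leq k$ on $\RR$.
\end{claim}

\begin{proof}
We may assume $x_0=0$. For $L>0$, define on $\bar\HH$
\[\Phi(x,y)=L\,\Psi\Big(k^3+\frac xL,\ \frac34k^4+\frac yL\Big),\qquad w=v-\Phi.\]
By Lemma \ref{lem:barrier}, the function $f=\cA\Phi$ is continuous and strictly decreasing in $y$. Moreover,
\[\Phi_y(x,0)\geq k\quad\text{for }x\geq0,\qquad\Phi_{xx}(x,0)=f(x,0)\quad\text{for }x<0.\]
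We show that $w$ is nonincreasing in $y$. This implies $q(x)\leq\Phi_y(x,0)$, and the right side tends to $k$ as $L\to\infty$.

Suppose otherwise that
\[F(x,y_1,y_2)=w(x,y_1)-w(x,y_2),\qquad0\leq y_2\leq y_1,\]
is positive somewhere. By \eqref{eq:lip}, Lemma \ref{lem:barrier}(i) and $a<1/3$, we have $w_y<0$ almost everywhere outside a bounded rectangle. So $F$ attains its maximum at some $(\bar x,y_1,y_2)$, with $y_2<y_1$. Fix constants $b_1,b_2$ with
\[f(\bar x,y_1)<b_1<b_2<f(\bar x,y_2).\]

For a small $\sigma>0$, set
\[M_1(x)=\max_{|y-y_1|\leq\sigma}\big[w(x,y)-(y-y_1)^4\big].\]
At $x=\bar x$ the only maximizer is $y_1$, so the maximizers tend to $y_1$ as $x\to\bar x$. Suppose that $\chi\in C^2(\RR)$ touches $M_1$ from above at a point $x$ near $\bar x$. Then $\tilde\Phi=\Phi+(y-y_1)^4+\chi$ touches $v$ from above at a point near $(\bar x,y_1)$. Around that point we have $\cA\tilde\Phi\leq b_1+\chi''$ almost everywhere.

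If $\chi''(x)<-b_1$, then the mollifications of the $C^{1,1}$ function $\tilde\Phi$ are strict classical supersolutions in a fixed neighborhood of the touching point. After making the contact strict by a quartic term, this contradicts $\cA v=0$. So $\chi''(x)\geq-b_1$, and $M_1+b_1x^2/2$ is convex near $\bar x$.

If $y_2>0$, set $M_2(x)=\min_{|y-y_2|\leq\sigma}[w(x,y)+(y-y_2)^4]$. The same argument shows that $M_2+b_2x^2/2$ is concave near $\bar x$.

If $y_2=0$, then $\bar x<0$. Indeed, otherwise $w_y(\bar x,0)\leq q(\bar x)-k<0$, and raising $y_2$ would increase $F$. In this case set $M_2(x)=w(x,0)=-\Phi(x,0)$. Then $M_2''=-f(x,0)<-b_2$ near $\bar x$.

In both cases, $M_1-M_2$ is strictly convex near $\bar x$. But $M_1-M_2\leq\max F$, with equality at $\bar x$. This is a contradiction.
\end{proof}

The two claims give $\sup q\leq\max\{\inf q,0\}$. Applying this to $-v(-x,y)$ gives $\inf q\geq\min\{\sup q,0\}$. Together, these force $q$ to be a constant $k$.

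Extend $v$ to $\RR^2$ by setting $v=ky$ for $y<0$. Suppose that $\chi\in C^2$ touches $v$ from above at $(x_0,0)$. Then $\D\chi(x_0,0)=(0,k)$. One half of the line $t\mapsto(x_0+t,kt)$ lies in $\{y\leq0\}$. On this half, $v$ is linear and has the same slope as $\chi$ at $t=0$. So the second derivative of $\chi$ in the direction $(1,k)$ is nonnegative, that is, $\cA\chi(x_0,0)\geq0$. Test functions from below are treated in the same way. Hence the extension solves the flat equation in $\RR^2$, and Case 1 applies.
\end{proof}

\section{\texorpdfstring{$C^{1,\alpha}$}{C(1,alpha)} estimates up to the boundary}\label{sec:reg}

Fix $\Omega,\beta,\alpha$ as in Theorem \ref{thm:reg}. All constants in this section may depend on them. Set $a=\alpha/(1-\alpha)$, so that
\[a<a_*,\qquad2a<\beta,\qquad\alpha=\frac a{1+a}<\min\Big\{\frac13,\beta\Big\}.\]
Let $\cU$ be the set of solutions of \eqref{eq:dirichlet} with $\|g\|_{C^{1,\beta}(\p\Omega)}\leq1$. The main step is an estimate for almost linear solutions.

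\begin{theorem}\label{thm:ereg}
There are $\e_0,C>0$ as follows. Suppose that $u\in\cU$, $z\in\bar\Omega$, $r>0$ and $\xi\neq0$ satisfy $r^\beta(1+|\xi|^{-1})\leq\e_0$ and
\begin{equation}\label{eq:almost-linear}
|u(w)-u(z)-\xi\cdot(w-z)|\leq\e_0|\xi|r\qquad\text{in }B(z,2r)\cap\bar\Omega.
\end{equation}
Then there is a vector $\xi_z$ with $|\xi_z|\leq C|\xi|$, such that
\[|u(w)-u(z)-\xi_z\cdot(w-z)|\leq C|\xi|r^{-\alpha}|w-z|^{1+\alpha}\qquad\text{in }B(z,r)\cap\bar\Omega.\]
\end{theorem}

We deduce this from Theorem \ref{thm:liouville} by an improvement of flatness that assumes flatness at many larger scales, a device used for instance in \cite{CRS}. The next lemma treats the scales at which $u$ is not yet almost linear.

\begin{lemma}\label{lem:dichotomy}
There is $\rho_0>0$ as follows. Suppose that $u\in\cU$, $z\in\bar\Omega$, $r\leq\rho_0$, $\kappa\geq r^{1+\alpha}$, and $|u-u(z)|\leq\kappa$ in $B(z,r)\cap\bar\Omega$. Then for some $\rho\in[\rho_0,1/4]$, one of the following holds:
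\begin{enumerate}[label=(\roman*),nosep]
\item $|u-u(z)|\leq\kappa\rho^{1+\alpha}$ in $B(z,\rho r)\cap\bar\Omega$;
\item \eqref{eq:almost-linear} holds with $\rho r$ in place of $r$, for some $\xi$ with $\rho_0\leq|\xi|r/\kappa\leq\rho_0^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:reg} assuming Theorem \ref{thm:ereg} and Lemma \ref{lem:dichotomy}]
By homogeneity we may assume $u\in\cU$, so $|u|\leq1$. Fix $r_1\leq\rho_0$ with $r_1^\beta+\rho_0^{-1}r_1^{\beta-\alpha}\leq\e_0$, and set $\Lambda=2r_1^{-1-\alpha}$. Given $z\in\bar\Omega$, apply Lemma \ref{lem:dichotomy} with $\kappa=\Lambda r^{1+\alpha}$. Start from $r=r_1$, and replace $r$ by $\rho r$ each time that (i) holds.

If this never stops, then $|u(w)-u(z)|\leq C|w-z|^{1+\alpha}$ on $\bar\Omega$, and we set $\xi_z=0$. Otherwise (ii) holds at some radius $r$. The same bound then holds for $|w-z|\geq\rho r$, and $\rho_0r^\alpha\leq|\xi|\leq Cr^\alpha$. By the choice of $r_1$, Theorem \ref{thm:ereg} applies at the radius $\rho r$, and gives a vector $\xi_z$ with $|\xi_z|\leq Cr^\alpha$. In both cases,
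\[|\xi_z|\leq C,\qquad|u(w)-u(z)-\xi_z\cdot(w-z)|\leq C|w-z|^{1+\alpha}\qquad\forall\,z,w\in\bar\Omega.\]
For $z,z'\in\bar\Omega$, the set $\Omega\cap B(z,|z-z'|)$ contains a disk of radius $c|z-z'|$. Comparing the two expansions on this disk gives $|\xi_z-\xi_{z'}|\leq C|z-z'|^\alpha$.
\end{proof}

Both remaining proofs use the following compactness lemma. Let $u_j\in\cU$, $z_j\in\bar\Omega$, $r_j\to0$ and $O_j\in SO(2)$. Set
\[T_j(x,y)=z_j+r_jO_j(x,\delta_jy),\qquad v_j=\frac{u_j\circ T_j-u_j(z_j)-\xi_j\cdot(T_j-z_j)}{\kappa_j},\]
and $\Omega_j=T_j^{-1}\Omega$. We consider two types of rescaling:
\begin{enumerate}[label=(\Alph*),nosep]
\item $\delta_j=1$, $\xi_j=0$, and $r_j^{1+\beta}/\kappa_j\to0$;
\item $\delta_j\to0$, $\xi_j=|\xi_j|O_j(1,0)\neq0$, $\kappa_j=|\xi_j|\delta_j^2r_j$, and $r_j^\beta(1+|\xi_j|^{-1})/\delta_j^2\to0$.
\end{enumerate}

\begin{lemma}\label{lem:compact}
Let $R\in(0,\infty]$. Suppose that $\limsup_j\sup_{K\cap\bar\Omega_j}|v_j|<\infty$ for each compact $K\subset B(R)$. Then along a subsequence, $\Omega_j$ converges locally to a set $P$ with $0\in\bar P$, which is the plane or an open half-plane. Moreover, there is $v\in C^0(\bar P\cap B(R))$ such that
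\[v_j(w_j)\to v(w)\qquad\text{whenever}\qquad\bar\Omega_j\ni w_j\to w\in B(R).\]
The function $v$ is affine on $\p P\cap B(R)$. In $P\cap B(R)$, it solves $\Delta_\infty v=0$ for type (A), and $\cA v=0$ for type (B).
\end{lemma}

\begin{proof}
Within distance $Cr_j$ of a boundary point, $\p\Omega$ deviates from its tangent line by $O(r_j^{1+\beta})$. There, the boundary values deviate from an affine function by $O(r_j^{1+\beta})$. After rescaling, these errors become
\[O(r_j^\beta/\delta_j)\qquad\text{and}\qquad O\big((1+|\xi_j|)r_j^{1+\beta}/\kappa_j\big),\]
and both tend to $0$. So we may assume $\Omega_j\to P$. If $\p P$ meets $B(R)$, then since $v_j$ is bounded, we may also assume that $v_j|_{\p\Omega_j}$ converges locally uniformly to an affine function $G$ on $\p P$.

We have $\Delta_\infty v_j=0$ for type (A), and $\cA_{\delta_j}v_j=0$ for type (B). By the interior Lipschitz estimates, a subsequence converges in $C^0_{\rm loc}(P\cap B(R))$ to a solution $v$ of the limit equation. Set $v=G$ on $\p P$. It remains to show that $v_j(w_j)\to G(\zeta)$ whenever $w_j\to\zeta\in\p P\cap B(R)$.

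Write $P=\{d>0\}$, where $d(w)=n\cdot(w-\zeta)$ and $|n|=1$. Given $\e>0$, choose $\sigma\leq1/4$ such that $B(\zeta,\sigma)\Subset B(R)$ and $|G-G(\zeta)|<\e/2$ on $\p P\cap B(\zeta,\sigma)$. Choose $A$ such that $A\sigma^2\geq1+2\sup_{B(\zeta,\sigma)\cap\Omega_j}|v_j|$ for all large $j$. Consider
\[\chi=G(\zeta)+\e+A|w-\zeta|^2+\Lambda(d-d^2).\]
For any fixed $\Lambda>0$, we have $v_j\leq\chi$ on $\p(\Omega_j\cap B(\zeta,\sigma))$ when $j$ is large. Also,
\[\D\chi=\Lambda(1-2d)n+O(A),\qquad\D^2\chi=2AI-2\Lambda\,n\otimes n.\]
For large $\Lambda$, the angle between $\D\chi$ and $\p P$ is bounded below independently of $\Lambda$. The same is true for the vector $(1,\chi_y)$: it is almost vertical if $n_2\neq0$, and it is bounded if $n_2=0$. So we may fix $\Lambda$ such that $\Delta_\infty\chi<0$ and $\cA\chi<0$ on $\bar{B(\zeta,\sigma)}$. Then also $\cA_{\delta_j}\chi<0$ for large $j$ in type (B).

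Hence $v_j\leq\chi$ in $\Omega_j\cap B(\zeta,\sigma)$, and $\limsup v_j(w_j)\leq G(\zeta)+\e$. The lower bound is proved in the same way, and the two barriers also show that $v$ is continuous at $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ereg}]
For a positive integer $K$, set $r_i=2^{-i}r$ and $\delta_i=2^{-ia}/K$. We call nonzero vectors $\xi_0,\dots,\xi_k$ a \emph{chain} if the following two conditions hold. First, for each $i\leq k$,
\begin{equation}\label{eq:chain1}
|u(z+w)-u(z)-\xi_i\cdot w|\leq|\xi_i|\delta_i^2r_i
\end{equation}
for all $w$ with $z+w\in\bar\Omega$ in the box
\[\mathcal B_i=\big\{|w\cdot\xi_i|\leq r_i|\xi_i|,\ |w\cdot\xi_i^\perp|\leq\delta_ir_i|\xi_i|\big\}.\]
Second, for each $i<k$,
\begin{equation}\label{eq:chain2}
\angle(\xi_i,\xi_{i+1})\leq2\delta_i,\qquad\big|\log|\xi_{i+1}|-\log|\xi_i|\big|\leq2\delta_i^2.
\end{equation}

\setcounter{claim}{0}
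\begin{claim}\label{claim:chain}
There is $K$ such that, whenever $r^\beta(1+|\xi_0|^{-1})\leq K^{-3}$ and $k\geq K$, every chain $\xi_0,\dots,\xi_k$ can be extended by one more vector.
\end{claim}

\begin{proof}
Otherwise, take a counterexample for each $K$, and let $K\to\infty$. We suppress the dependence on $K$. By \eqref{eq:chain2}, the ratio $|\xi_k|/|\xi_0|$ is bounded above and below. Since $2a<\beta$, we get $r_k^\beta(1+|\xi_k|^{-1})/\delta_k^2\leq C/K$. So $(z,r_k,\delta_k,\xi_k)$ defines a rescaling of type (B). Denote the rescaled functions by $v_K$.

Let $i\leq k$ and $R=2^{k-i}$, so that $r_i=Rr_k$ and $\delta_i=R^a\delta_k\leq1$. Summing \eqref{eq:chain2}, we obtain
\[\angle(\xi_i,\xi_k)\leq C\delta_i,\qquad|(\xi_i-\xi_k)\cdot\xi_k|\leq C\delta_i^2|\xi_k|^2,\qquad|\xi_i\cdot\xi_k^\perp|\leq C\delta_i|\xi_k|^2.\]
By the first bound, in the rescaled coordinates $\mathcal B_i$ contains $\{|x|\leq cR,\ |y|\leq cR^{1+a}\}$. By the other two bounds and \eqref{eq:chain1}, we have $|v_K|\leq CR^{1+2a}$ at the points of this set where $v_K$ is defined.

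So Lemma \ref{lem:compact} applies in the whole plane, and the limit $v$ satisfies \eqref{eq:growth}. By Theorem \ref{thm:liouville} and $v(0)=0$, we have $v=b_1x+b_2y$. Taking $i=k$ in \eqref{eq:chain1} gives $|v|\leq1$ in $\bar P\cap[-1,1]^2$. Since $\bar P$ contains one of any two opposite points, it follows that $|b_1|+|b_2|\leq1$.

Now set
\[\xi_{k+1}=(1+b_1\delta_k^2)\,\xi_k+b_2\delta_k\,\xi_k^\perp.\]
Then \eqref{eq:chain2} holds for $i=k$ when $K$ is large. In the rescaled coordinates, $\mathcal B_{k+1}$ lies in a fixed compact set. On this set, the left side of \eqref{eq:chain1} for $i=k+1$ equals
\[|\xi_k|\delta_k^2r_k\,|v_K-b_1x-b_2y|=o(1)\,|\xi_k|\delta_k^2r_k.\]
So the chain extends when $K$ is large, which is a contradiction.
\end{proof}

Fix this $K$, and set $\e_0=K^{-3}2^{-K(1+2a)}$. By \eqref{eq:almost-linear}, the vectors $\xi_0=\dots=\xi_K=\xi$ form a chain. By Claim \ref{claim:chain}, it extends indefinitely. By \eqref{eq:chain2}, the vectors $\xi_i$ converge to some $\xi_z$, with $|\xi_i-\xi_z|\leq C|\xi|\delta_i$. The box $\mathcal B_i$ contains the disk of radius $\sigma_i=\delta_ir_i=2^{-i(1+a)}r/K$. So in $B(z,\sigma_i)\cap\bar\Omega$ we have
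\[|u(w)-u(z)-\xi_z\cdot(w-z)|\leq C|\xi|\delta_i\sigma_i\leq C|\xi|r^{-\alpha}\sigma_i^{1+\alpha}.\]
This proves the theorem for $|w-z|<r/K$. For $r/K\leq|w-z|<r$, it follows directly from \eqref{eq:almost-linear}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dichotomy}]
Suppose that there is a counterexample for each $\rho_0=1/j$. Then $r_j^{1+\beta}/\kappa_j\leq r_j^{\beta-\alpha}\to0$, so we have a rescaling of type (A), with $O_j=I$. Lemma \ref{lem:compact} with $R=1$ gives an $\infty$-harmonic limit $v$ with $v(0)=0$. By Theorems \ref{thm:interior} and \ref{thm:hong}, $v$ is differentiable at $0$. Set $\zeta=\D v(0)$.

If $\zeta\neq0$, choose $\rho\leq1/4$ such that $|v-\zeta\cdot w|\leq\frac12\e_0|\zeta|\rho$ in $B(2\rho)\cap\bar P$. Then (ii) holds for large $j$, with $\xi=\kappa_j\zeta/r_j$.

If $\zeta=0$, we claim that $|v(w)|\leq C|w|^{4/3}$ near $0$. When $0\in P$, this is Theorem \ref{thm:interior}. When $0\in\p P$, the affine boundary values of $v$ must vanish identically. Then Remark \ref{rmk:reflection} extends $v$ across $\p P$, and Theorem \ref{thm:interior} applies again. Since $\alpha<1/3$, we may choose $\rho\leq1/4$ with $|v|\leq\frac12\rho^{1+\alpha}$ in $B(\rho)\cap\bar P$. Then (i) holds for large $j$.

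Both cases contradict the choice of the sequence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar67} G. Aronsson, \emph{Extension of functions satisfying Lipschitz conditions}, Ark. Mat. 6 (1967).
\bibitem{Ar84} G. Aronsson, \emph{On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Manuscripta Math. 47 (1984).
\bibitem{Br22} K. K. Brustad, \emph{The infinity-potential in the square}, preprint (2022).
\bibitem{Br26} K. K. Brustad, \emph{Infinity-harmonic functions in the plane: regularity by injectivity}, arXiv:2606.08257.
\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).
\bibitem{CEG} M. G. Crandall, L. C. Evans, R. F. Gariepy, \emph{Optimal Lipschitz extensions and the infinity Laplacian}, Calc. Var. Partial Differential Equations 13 (2001).
\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
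\bibitem{ES} L. C. Evans, O. Savin, \emph{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations 32 (2008).
\bibitem{ESm} L. C. Evans, C. K. Smart, \emph{Everywhere differentiability of infinity harmonic functions}, Calc. Var. Partial Differential Equations 42 (2011).
\bibitem{Ho13} G. Hong, \emph{Boundary differentiability of infinity harmonic functions}, Nonlinear Anal. 93 (2013).
\bibitem{Ho14} G. Hong, \emph{Counterexample to $C^1$ boundary regularity of infinity harmonic functions}, Nonlinear Anal. 104 (2014).
\bibitem{Je} R. Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Rational Mech. Anal. 123 (1993).
\bibitem{Li} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988).
\bibitem{Mo} R. Moser, \emph{The streamlines of $\infty$-harmonic functions obey the inverse mean curvature flow}, Comm. Partial Differential Equations 47 (2022).
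\bibitem{OAI} OpenAI, \emph{Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint (2026), github.com/openai/math.
\bibitem{Sa} O. Savin, \emph{$C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Ration. Mech. Anal. 176 (2005).
\bibitem{WY} C. Wang, Y. Yu, \emph{$C^1$-boundary regularity of planar infinity harmonic functions}, Math. Res. Lett. 19 (2012).
\bibitem{WJ} J. Wang, F. Jiang, \emph{Regularity for degenerate or singular fully nonlinear elliptic equations with Hamiltonian terms and applications}, arXiv:2606.11607.
\bibitem{Xu} K. Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.
\end{thebibliography}
\end{document}
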